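\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Dd}{\mathcal D}
\newcommand{\g}{\mathfrak g}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{Complete K\"ahler metrics on open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every even dimension at least four, we find a parallelizable open
manifold which has K\"ahler metrics but no complete one, whatever the
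complex structure. Its handles exceed the Stein bound on the index by
just one. We then prove that the fundamental group of a complete K\"ahler
manifold with simply connected ends is 1-formal, has at most one end, and
is virtually nilpotent if it is virtually polycyclic. Nothing is assumed
about curvature, volume or convexity. As an application, a solvmanifold
with a point removed has a complete K\"ahler metric if and only if the
solvmanifold is diffeomorphic to a flat K\"ahler manifold.
\end{abstract}

\maketitle

\section*{Introduction}

The topology of a compact K\"ahler manifold is severely restricted. Its
cohomology satisfies the hard Lefschetz theorem. Its fundamental group is
1-formal \cite{DGMS}, has at most one end \cite{Gr1,ABR}, and is virtually
nilpotent if it is polycyclic \cite{AN}. A K\"ahler nilmanifold is a torus
\cite{BG}, and a K\"ahler solvmanifold is a finite quotient of one
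\cite{Ar,BC,Ha}.

Open manifolds are much more flexible. A parallelizable open $2n$-manifold
immerses in $\C^n$ \cite{Hi}, so it has a flat K\"ahler metric. According
to the recent preprint \cite{GLA}, every almost complex structure on an
open manifold is homotopic to an integrable one. Complete metrics are also
plentiful. Eliashberg \cite{El} proved that for $n\geq3$, an open almost
complex $2n$-manifold built from handles of index at most $n$ has a Stein
structure, and therefore a complete K\"ahler metric. Gompf \cite{Go}
proved the same for $n=2$, up to homeomorphism. The bound on the index is
not necessary, since Grauert \cite{Gra} found complete K\"ahler metrics on
manifolds such as $\C^n\setminus\{0\}$.

This raises the question of whether every open almost complex manifold
admits a complete K\"ahler metric, for some complex structure. The earlier
restrictions known to us do not decide it. Some concern a fixed complex
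structure: a domain in $\C^n$ which is the interior of its closure is
Stein if it has a complete K\"ahler metric \cite{DP}. Others concern
topology, but require control of the metric at infinity, through curvature
bounds, bounded geometry or a plurisubharmonic exhaustion
\cite{Gr2,Li,NR}.

We answer the question in the negative in every dimension $2n\geq4$. The
manifold $S^{n-1}\times S^{n+1}$ with a point removed is a counterexample,
so Eliashberg's range is the largest in which a bound on the index
guarantees a complete K\"ahler metric. Our main result is that, when the
ends are simply connected, completeness alone forces all three of the
restrictions on the fundamental group listed above. This lets us settle
the existence problem for the families in Table~1.

\begin{center}
\vskip6pt
{\small
\begin{tabular}{|l|l|}
\hline
Closed manifold $X$ & $X\setminus\{p\}$ is complete K\"ahler exactly when\\
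\hline
$S^a\times S^b$ & $a=b$\\
Compact complex surface & $b_1(X)$ is even\\
Nilmanifold & $X$ is a torus\\
Solvmanifold & $X$ admits a flat K\"ahler metric\\
\hline
\end{tabular}
\vskip6pt
\emph{Table 1: Punctured manifolds of dimension $2n\geq4$. The complex
structure on $X\setminus\{p\}$ is arbitrary.}}
\vskip6pt
\end{center}

Section~\ref{s:harm} recalls the $L^2$ Hodge theory that we use.
Section~\ref{s:lef} derives from it a Lefschetz theorem for compactly
supported classes, and the first counterexamples. That step is a short
combination of standard facts \cite{An,Gr2}. The rest needs more, because
$L^2$ harmonic forms can be exact and their products need not be in $L^2$.
In Section~\ref{s:ends} we show that simply connected ends are parabolic
unless the manifold is itself simply connected. This removes both
difficulties in degree one. Section~\ref{s:groups} contains the theorems
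on fundamental groups, and Section~\ref{s:solv} treats solvmanifolds. We
do not characterize complete K\"ahler manifolds in general, and we prove
formality only in degree one.

Throughout, manifolds are connected and $n\geq2$. Cohomology has real
coefficients unless others are indicated, and $\|\cdot\|$ is the $L^2$
norm.

\section{Complete K\"ahler manifolds}\label{s:harm}

Let $M$ be a complete oriented Riemannian manifold. Let $D$ be a flat
connection on a vector bundle over $M$ with a metric, which need not be
parallel. We write $\Omega_c$ for the compactly supported smooth forms
with values in this bundle, and set $\Delta_D=DD^*+D^*D$. Let $\Hh^k(D)$
be the space of smooth $L^2$ forms $\eta$ of degree $k$ with
$D\eta=D^*\eta=0$, and let $P$ be the orthogonal projection onto it. For
ordinary real forms we write $\Delta$ and $\Hh^k$.

The next lemma is standard for $D=d$; see \cite{An,Gr2}. We recall the
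proof to make clear that no bound on the connection is needed.

\begin{lemma}\label{l:hodge}
\begin{enumerate}
\item A smooth $L^2$ form $\eta$ with $\Delta_D\eta=0$ lies in $\Hh(D)$.
\item If $a\in\Omega_c$ and $Da=0$, then $a-Pa$ lies in the $L^2$ closure
of $D\Omega_c$, and it is exact on $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi$ be a compactly supported function. Expanding
$\langle\Delta_D\eta,\chi^2\eta\rangle=0$ and applying the Cauchy--Schwarz
inequality gives
\[
\|\chi D\eta\|^2+\|\chi D^*\eta\|^2\leq4\sup|d\chi|^2\,\|\eta\|^2 .
\]
By completeness we may take $\chi=1$ on any given compact set with
$\sup|d\chi|$ arbitrarily small. This proves (1).

The spaces $D\Omega_c$ and $D^*\Omega_c$ are orthogonal. By elliptic
regularity, the orthogonal complement of their sum is $\Hh(D)$. Since
$a\perp D^*\Omega_c$, the form $a-Pa$ lies in the closure of $D\Omega_c$.
It therefore pairs to zero with every closed compactly supported form with
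values in the dual bundle. It is exact by Poincar\'e duality.
\end{proof}

Now let $M$ be K\"ahler, of complex dimension $n$ and with K\"ahler form
$\omega$. Then $\Delta$ commutes with $\omega\wedge$ and with the
projections onto types. These operators are bounded, so by
Lemma~\ref{l:hodge} they preserve $\Hh^\bullet\otimes\C$. In particular,
the elements of $\Hh^\bullet$ are annihilated by $d^c=i(\delbar-\del)$.

We will often use the following consequence of the Poincar\'e inequality.
If $u_j$ are functions such that $du_j$ converges in $L^2$, then there are
constants $c_j$ such that $u_j-c_j$ converges in $L^2$ on compact sets.

\begin{lemma}\label{l:ddc}
Let $\gamma$ be a smooth real $L^2$ 1-form on a complete K\"ahler
manifold, with $dd^c\gamma=0$. Then
\[
\gamma=\eta+du+d^cv ,
\]
where $\eta\in\Hh^1$, and $u,v$ are smooth real functions with
$du,dv\in L^2$.
\end{lemma}

\begin{proof}
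The K\"ahler identities give $d^*d^c=0$ on functions, so $dC_c^\infty$ and
$d^cC_c^\infty$ are orthogonal. The projections of $\gamma$ onto their
closures have the form $du$ and $d^cv$. The functions $u,v$ are smooth,
because $\Delta u=d^*\gamma$ and $\Delta v=(d^c)^*\gamma$. The remainder
$\eta$ satisfies $d^*\eta=(d^c)^*\eta=0$ and $dd^c\eta=0$.

The $(1,0)$ part $\beta$ of $\eta$ thus satisfies
$\del^*\beta=\delbar^*\beta=0$ and $\del\delbar\beta=0$. Both $\del$ and
$\del^*$ anticommute with both $\delbar$ and $\delbar^*$, so
\[
\Delta^2\beta=4(\del\del^*+\del^*\del)\,\delbar^*\delbar\beta=0 .
\]
On a complete manifold, every power of $\Delta$ is essentially
self-adjoint on compactly supported forms \cite{Ch}. Hence $\beta$ is in
the kernel of the square of the self-adjoint Laplacian, and so
$\Delta\beta=0$. By Lemma~\ref{l:hodge}, $\eta\in\Hh^1$.
\end{proof}

\subsection{Examples}

Every existence statement in Table~1 comes from one of two well-known
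constructions.

\begin{example}[Stein manifolds]\label{e:stein}
A Stein manifold embeds properly in some $\C^N$, and the induced K\"ahler
metric is complete.
\end{example}

\begin{example}[Punctures]\label{e:punct}
Let $(X,\omega)$ be compact K\"ahler, and let $z$ be a coordinate system
centred at $p$. Put $s=-\log|z|^2$. Near $p$ we have
\[
dd^c(-\log s)\geq s^{-2}\,ds\wedge d^cs .
\]
Let $\chi$ be a cut-off function with small support, equal to $1$ near
$p$. For small $\epsilon>0$, the form
$\omega-\epsilon\,dd^c(\chi\log s)$ is K\"ahler on $X\setminus\{p\}$. It
is complete, since $\int^\infty ds/s$ diverges.
\end{example}

\section{The Lefschetz obstruction}\label{s:lef}

The compactly supported cohomology $H_c^\bullet(M)$ is a module over
$H^\bullet(M)$, so the K\"ahler class acts on it.

\begin{theorem}\label{t:lef}
Let $M$ be a complete K\"ahler manifold of complex dimension $n$. Let $a$
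be a closed compactly supported $k$-form, with $k\leq n$, such that
\[
[\omega^{n-k}\wedge a]=0\quad\text{in } H_c^{2n-k}(M).
\]
Then $a$ lies in the $L^2$ closure of $d\Omega_c$, and its class in
$H^k(M)$ is zero.
\end{theorem}

\begin{proof}
By Lemma~\ref{l:hodge}, $a-Pa$ lies in the closure of $d\Omega_c$. This
closure is preserved by $\omega\wedge$, and by hypothesis it contains
$\omega^{n-k}\wedge a$. It therefore contains $\omega^{n-k}\wedge Pa$.
That form is also in $\Hh^{2n-k}$, so it vanishes. Multiplication by
$\omega^{n-k}$ is pointwise injective on $k$-forms, so $Pa=0$. Both
conclusions now follow from Lemma~\ref{l:hodge}.
\end{proof}

\begin{corollary}\label{c:lef}
Let $X$ be a closed $2n$-manifold and $S\subset X$ a nonempty finite set.
Suppose that $X\setminus S$ is homeomorphic to an open subset of a
complete K\"ahler manifold $M$. Then there is a class $w\in H^2(X)$ such
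that
\[
w^{n-k}\colon H^k(X)\longrightarrow H^{2n-k}(X)
\]
is an isomorphism for $1\leq k\leq n$. In particular, the odd-degree Betti
numbers of $X$ are even.
\end{corollary}

\begin{proof}
Regard $U=X\setminus S$ as a subset of $M$. It is orientable, and hence so
is $X$. The map $H^j(X)\to H^j(U)$ is bijective for $j\leq2n-2$. The map
$H^j_c(U)\to H^j(X)$ is surjective for $j=1$ and bijective for $j\geq2$.

Let $w$ be the class which restricts to $[\omega]|_U$. Suppose that
$x\in H^k(X)$ satisfies $w^{n-k}x=0$, and lift $x$ to $a\in H^k_c(U)$.
Then $[\omega]^{n-k}a$ vanishes in $H_c^{2n-k}(U)$, and hence in
$H_c^{2n-k}(M)$. By Theorem~\ref{t:lef}, $a$ maps to zero in $H^k(M)$, and
so in $H^k(U)$. Since $k\leq2n-2$, this gives $x=0$.

Surjectivity follows from Poincar\'e duality. For odd $k$, the pairing
$(x,y)\mapsto\int_Xxyw^{n-k}$ on $H^k(X)$ is then skew and nondegenerate.
\end{proof}

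The case $k=0$ has to be omitted, as $\C^n=S^{2n}\setminus\{p\}$ shows.

\begin{theorem}\label{t:example}
For each $n\geq2$, the manifold
$M_n=(S^{n-1}\times S^{n+1})\setminus\{p\}$ is parallelizable, has a flat
K\"ahler metric, and is built from handles of index at most $n+1$. It is
not homeomorphic to a complete K\"ahler manifold, nor to an open subset of
one.
\end{theorem}

\begin{proof}
Being open and stably parallelizable, $M_n$ is parallelizable, so it
immerses in $\C^n$ \cite{Hi}. Its handles have indices $0$, $n-1$ and
$n+1$.

Let $x$ generate $H^{n-1}(S^{n-1}\times S^{n+1})$. A class $w$ of degree
two is zero if $n\neq3$, and is a multiple of $x$ if $n=3$. In both cases
$wx=0$, and Corollary~\ref{c:lef} applies.
\end{proof}

Note that $M_n$ is simply connected for $n\geq3$.

\begin{example}[Products of spheres]
The same argument excludes $(S^a\times S^b)\setminus\{p\}$ when
$1\leq a<b$. When $a=b$, a complete K\"ahler metric exists. For $a=2$ this
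is Example~\ref{e:punct}. For $a\geq3$ it follows from Eliashberg's
theorem and Example~\ref{e:stein}.
\end{example}

\begin{example}[Complex surfaces]
A compact complex surface with even $b_1$ is K\"ahler \cite{Bu,La}, so
Example~\ref{e:punct} applies to it. If $b_1$ is odd, then
Corollary~\ref{c:lef} excludes complete K\"ahler metrics for every complex
structure on the punctured surface.
\end{example}

\section{Simply connected ends}\label{s:ends}

\begin{definition}
An open manifold \emph{has simply connected ends} if it is diffeomorphic
to the interior of a compact manifold whose boundary components are simply
connected.
\end{definition}

Such a manifold $M$ is the union of a compact manifold with boundary $W$
and finitely many ends $E\cong\Sigma\times[0,\infty)$, one for each
component $\Sigma$ of $\del W$. Each end lifts diffeomorphically to every
covering of $M$, so finite coverings of $M$ again have simply connected
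ends. A closed 1-form with values in a flat bundle is exact on each end,
and is therefore cohomologous to a compactly supported one.

In this section, $M$ is a complete K\"ahler manifold with simply connected
ends and $\pi_1(M)\neq1$. We begin by showing that $M$ is parabolic. The
idea of testing the ends of a K\"ahler manifold against functions of
finite energy comes from \cite{Gr1,Li,NR}.

\begin{lemma}\label{l:cover}
Let $\varphi$ be a smooth function on the universal covering
$\widetilde M$ such that $d\varphi$ has compact support. Then there are
$g_j\in C_c^\infty(\widetilde M)$ with $\|d\varphi-dg_j\|\to0$.
\end{lemma}

\begin{proof}
We have $H_c^{2n-1}(\widetilde M)\cong H_1(\widetilde M)=0$, so
Theorem~\ref{t:lef} applies to $d\varphi$.
\end{proof}

\begin{theorem}\label{t:par}
There are functions $\chi_j\in C_c^\infty(M)$ with $0\leq\chi_j\leq1$ and
$\|d\chi_j\|\to0$, such that $\chi_j=1$ on any given compact set for all
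large $j$.
\end{theorem}

\begin{proof}
Fix an end $E$. Since $\pi_1(M)\neq1$, it has two disjoint lifts $E'$ and
$E''$ in $\widetilde M$. Choose $\varphi$ supported in the interior of
$E'$ and equal to $1$ on $E'$ outside a compact set. Put
$u_j=\varphi-g_j$, with $g_j$ as in Lemma~\ref{l:cover}. Since
$\|du_j\|\to0$, there are constants $c_j$ with $u_j-c_j\to0$ in $L^2$ on
compact sets.

After passing to a subsequence, either $|c_j|\geq\frac12$ for all $j$, or
$|c_j-1|\geq\frac12$ for all $j$. In the first case let $v_j=u_j/c_j$ on
$E''$. In the second let $v_j=(u_j-1)/(c_j-1)$ on $E'$. Both lifts are
isometric to $E$, so we may regard $v_j$ as a function on $E$. It vanishes
outside a compact set, $\|dv_j\|\to0$, and $v_j\to1$ in $L^2$ on compact
sets. We carry out this construction on every end.

Given a compact set $K$, choose $\rho\in C_c^\infty(M)$ equal to $1$ near
$K\cup W$. The function $\rho+(1-\rho)v_j$ has compact support and equals
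$1$ on $K$. Its differential
\[
(1-v_j)\,d\rho+(1-\rho)\,dv_j
\]
tends to zero in $L^2$. Compose it with a fixed smooth Lipschitz map
$\R\to[0,1]$ which fixes $0$ and $1$. Letting $K$ exhaust $M$ and taking a
diagonal sequence completes the proof.
\end{proof}

The hypothesis $\pi_1(M)\neq1$ is needed, since the conclusion fails for
flat $\C^n$. Parabolicity gives the usual maximum principle.

\begin{lemma}\label{l:bounded}
Let $\mu$ be a bounded positive smooth function on an end $E$. If $u$ is
smooth on $E$, with $du\in L^2(E)$ and $d^*(\mu\,du)=0$, then $u$ is
bounded.
\end{lemma}

\begin{proof}
We may assume that $u$ is real. Choose $m>\max_{\del E}u$, and put
$v=\min(\max(u-m,0),1)$. This function is locally Lipschitz and vanishes
near $\del E$. Testing the equation against $\chi_jv$ gives
\[
\int_E\mu\chi_j|dv|^2=-\int_E\mu v\,\langle du,d\chi_j\rangle
\longrightarrow0 .
\]
Hence $v=0$, that is, $u\leq m$. The same argument applies to $-u$.
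\end{proof}

In particular, a form $\alpha\in\Hh^1$ has a bounded primitive on each
end. This allows us to identify $L^2$ harmonic 1-forms with cohomology,
even for local systems that are not unitary.

\begin{theorem}\label{t:hodge}
Let $\nabla$ be a flat unitary connection on a Hermitian line bundle over
$M$. Let $\alpha\in\Hh^1$ and $D=\nabla+\alpha$. Then the natural map
$\Hh^1(D)\to H^1(M,D)$ is an isomorphism.
\end{theorem}

\begin{proof}
Every class has a compactly supported representative, so the map is
surjective by Lemma~\ref{l:hodge}.

Suppose that $Du\in\Hh^1(D)$. On an end, trivialize the bundle by a
$\nabla$-parallel unit section, and write $\alpha=dq$ with $q$ bounded.
Then $D=e^{-q}\,d\,e^{q}$. Hence $d(e^qu)\in L^2$, and the equation
$D^*Du=0$ becomes
\[
d^*\bigl(e^{-2q}d(e^qu)\bigr)=0 .
\]
By Lemma~\ref{l:bounded}, $u$ is bounded on each end, and so on $M$.
Therefore
\[
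0=\int_M\langle Du,D(\chi_ju)\rangle
=\int_M\chi_j|Du|^2+\int_M\langle Du,u\,d\chi_j\rangle
\longrightarrow\|Du\|^2 ,
\]
and $Du=0$.
\end{proof}

\begin{corollary}\label{c:hodge}
There is a decomposition $H^1(M,\C)=\Hh^{1,0}\oplus\Hh^{0,1}$ into
conjugate subspaces, preserved by the holomorphic isometries of $M$.
\end{corollary}

\section{Fundamental groups}\label{s:groups}

We can now prove the main result.

\begin{theorem}\label{t:main}
Let $M$ be a complete K\"ahler manifold with simply connected ends, and
let $\pi=\pi_1(M)$. Then:
\begin{enumerate}
\item $\pi$ has at most one end;
\item $\pi$ is 1-formal;
\item if $\pi$ is virtually polycyclic, then it is virtually nilpotent.
\end{enumerate}
\end{theorem}

\begin{remark}
Neither hypothesis can be dropped. Any finitely presented group is the
fundamental group of a Stein manifold, by \cite{El}. It is also the
fundamental group of a closed hypersurface in $\R^{2n+1}$, namely the
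boundary of a regular neighbourhood of a 2-complex. Removing a point from
this hypersurface gives a parallelizable manifold with a spherical end,
which has a flat K\"ahler metric.
\end{remark}

All three statements hold for finite groups. We therefore assume that
$\pi$ is infinite, so that Section~\ref{s:ends} applies to every finite
covering of $M$.

\subsection{Ends of the group}

\begin{proof}[Proof of Theorem~\ref{t:main}(1)]
If $\pi$ has two ends, then some finite covering of $M$ has fundamental
group $\Z$. This contradicts Corollary~\ref{c:hodge}.

Suppose that $\pi$ has infinitely many ends. Then it is nonamenable. It
acts cocompactly on the preimage $\widetilde W\subset\widetilde M$ of $W$,
so there is a constant $C$ with
\begin{equation}\label{eq:gap}
\|g\|_{L^2(\widetilde W)}\leq C\|dg\|_{L^2(\widetilde W)}
\qquad\text{for all } g\in C_c^\infty(\widetilde M);
\end{equation}
compare \cite{Br}. Indeed, take a compact connected domain whose
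translates cover $\widetilde W$. The averages of $g$ over these translates
form a finitely supported function on $\pi$. By nonamenability, its
$\ell^2$ norm is bounded by a multiple of the $\ell^2$ norm of its
differences along generators. The Poincar\'e inequality bounds these
differences, and the deviation of $g$ from its averages, in terms of $dg$.

Since $\widetilde W$ has more than one end, it carries a smooth function
$\varphi$ such that $d\varphi$ has compact support and the sets
$\{\varphi=0\}$ and $\{\varphi=1\}$ both have infinite volume. The
components of $\del\widetilde W$ are compact, and $\varphi$ is constant
near all but finitely many of them. So $\varphi$ extends to $\widetilde M$
with $d\varphi$ compactly supported.

Take $g_j$ as in Lemma~\ref{l:cover}. By \eqref{eq:gap}, they converge in
$L^2(\widetilde W)$ to a function $g$ with $dg=d\varphi$. Then $\varphi$
differs from an $L^2$ function on $\widetilde W$ by a constant, which is
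impossible.
\end{proof}

\subsection{Formality in degree one}

We follow the $dd^c$ method of Deligne, Griffiths, Morgan and Sullivan
\cite{DGMS}. Lemma~\ref{l:ddc} applies only to forms in $L^2$, so we need
a class of bounded potentials which is stable under their inductive
construction.

For an end $E$, let $\Dd(E)$ be the space of functions $F$ which are
smooth on $E$, holomorphic in its interior, and satisfy $dF\in L^2(E)$.
They are bounded, by Lemma~\ref{l:bounded}. Since $E$ is simply connected,
every closed holomorphic $L^2$ 1-form on $E$ lies in $d\Dd(E)$.

\begin{definition}
A smooth real function on $M$ is \emph{tame} if on each end $E$ it is a
finite sum $\sum F_k\overline G_k$ with $F_k,G_k\in\Dd(E)$. A real 1-form
is \emph{tame} if it equals $\eta+d^cf$, with $\eta\in\Hh^1$ and $f$ tame.
\end{definition}

Tame functions are bounded. Tame 1-forms are $d^c$-closed and lie in
$L^2$. On each end, a tame 1-form is a finite sum of terms
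$\overline G\,dF$ and $F\,d\overline G$ with $F,G\in\Dd(E)$.

\begin{lemma}\label{l:tame}
Let $\sigma$ be a finite sum of products of two tame 1-forms. If
$\sigma=dd^cf$, with $f$ real and $df\in L^2$, then $f$ is tame.
\end{lemma}

\begin{proof}
We work on an end $E$. The form $\sigma$ has type $(1,1)$, so it is a sum
of terms $(F'dF)\wedge\overline{G'dG}$ with all four functions in
$\Dd(E)$. These functions are bounded. Hence
\[
\sigma=\sum_{k=1}^r\theta_k\wedge\overline\zeta_k ,
\]
where $\theta_k$ and $\zeta_k$ are holomorphic $L^2$ 1-forms on $E$. Take
$r$ minimal. Then the $\theta_k$ are linearly independent over $\C$, and
so are the $\zeta_k$.

The equation $\del\sigma=0$ reads
$\sum\del\theta_k\wedge\overline\zeta_k=0$. Expand it as a power series in
$z$ and $\bar z$ about an interior point. The coefficient of each monomial
$z^I dz_a\wedge dz_b$ is a linear relation, with constant coefficients,
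among the germs of the $\overline\zeta_k$. All these relations are
trivial, so $\del\theta_k=0$ by analytic continuation. In the same way,
$\delbar\sigma=0$ gives $\del\zeta_k=0$.

Thus $\theta_k=dF_k$ and $\zeta_k=dG_k$ with $F_k,G_k\in\Dd(E)$. Since
$dd^c=2i\del\delbar$ and $\sigma$ is real,
\[
\sigma=dd^ch,\qquad
h=\operatorname{Re}\Bigl(\frac1{2i}\sum F_k\overline G_k\Bigr).
\]
The function $f-h$ is pluriharmonic, and its differential is in $L^2(E)$.
It is therefore the real part of an element of $\Dd(E)$.
\end{proof}

\begin{lemma}\label{l:solve}
Let $\sigma$ be a 2-form of one of the following kinds:
\begin{enumerate}
\item a closed form $\sum d^cf_k\wedge\xi_k$, with $f_k$ and $\xi_k$ tame;
\item an exact form $\sum\alpha_k\wedge\beta_k$, with
$\alpha_k,\beta_k\in\Hh^1$.
\end{enumerate}
Then $\sigma=dd^cf$ for a tame function $f$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:tame}, it is enough to find a real $f$ with $df\in L^2$.

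In case (1), $\sigma=d^c\gamma$, where $\gamma=\sum f_k\xi_k$ is in $L^2$.
Since $\sigma$ is closed, Lemma~\ref{l:ddc} gives $\gamma=\eta+du+d^cv$.
Hence $\sigma=-dd^cu$.

In case (2), write $\alpha_k=a_k+dq_k$, with $a_k$ compactly supported and
$q_k$ bounded. Then
\[
\sigma=\sum a_k\wedge\beta_k+d\Bigl(\sum q_k\beta_k\Bigr).
\]
The first sum is exact and has compact support. Any primitive of it is
closed far out on each end, and so is exact there. It can therefore be
replaced by a compactly supported primitive. Thus $\sigma=d\gamma$ with
$\gamma\in L^2$. Since $d^c\sigma=0$, Lemma~\ref{l:ddc} applies to
$\gamma$ and gives $\sigma=dd^cv$.
\end{proof}

Recall how the 1-minimal model $\psi\colon\wedge V\to\Omega^\bullet(M)$ is
built. The space $V=V_1\oplus V_2\oplus\cdots$ is concentrated in degree
one. We have $dV_1=0$, and $\psi$ identifies $V_1$ with $H^1(M)$. The
differential identifies $V_{j+1}$ with the kernel of
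\[
H^2\bigl(\wedge(V_1\oplus\cdots\oplus V_j)\bigr)\longrightarrow H^2(M).
\]
For $v$ in a basis of $V_{j+1}$, one takes $\psi(v)$ to be any primitive
of $\psi(dv)$. The resulting map $H^2(\wedge V)\to H^2(M)$ is injective.
The group $\pi$ is 1-formal, that is, its Malcev Lie algebra has a
quadratic presentation, if and only if $\wedge^2V_1\to H^2(\wedge V)$ is
surjective \cite[Chapter~3]{ABCKT}.

\begin{proof}[Proof of Theorem~\ref{t:main}(2)]
By Theorem~\ref{t:hodge}, we may take $\psi(V_1)=\Hh^1$. We claim that
$\psi$ can be chosen so that, for all $j\geq2$ and $v\in V_j$, we have
$\psi(v)=d^cf$ with $f$ tame.

Suppose this has been done up to $V_j$. Let
$z\in\wedge^2(V_1\oplus\cdots\oplus V_j)$ be closed. Write $z=z'+z''$,
where $z'\in\wedge^2V_1$ and $z''$ is in the ideal generated by
$V_2,\dots,V_j$. The element $z'$ is closed, and hence so is $z''$. By
Lemma~\ref{l:solve}(1), $\psi(z'')$ is $dd^c$ of a tame function. If
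$\psi(z)$ is exact, then so is $\psi(z')$, and Lemma~\ref{l:solve}(2)
applies to it. In that case $\psi(z)=d(d^cf)$ with $f$ tame. This proves
the claim.

We have also seen that $\psi(z'')$ is exact for every closed
$z\in\wedge^2V$. Since $\psi$ is injective on $H^2$, the element $z$ is
cohomologous to $z'\in\wedge^2V_1$.
\end{proof}

\subsection{Polycyclic groups}

The next lemma carries Simpson's circle action on Higgs line bundles
\cite{Si} over to $M$. For a character $\varrho\colon\pi\to\C^*$, we write
$\C_\varrho$ for the corresponding module.

\begin{lemma}\label{l:jump}
If $H^1(\pi,\C_\varrho)\neq0$ for some character $\varrho$ which is not
unitary, then the same holds for infinitely many characters.
\end{lemma}

\begin{proof}
By Theorem~\ref{t:hodge}, $\varrho$ is the monodromy of a connection
$\nabla+\theta+\overline\theta$. Here $\nabla$ is flat and unitary, and
$\theta\in\Hh^{1,0}$ is nonzero. For $|t|=1$, put
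\[
D_t=\nabla+t\theta+\overline{t\theta},\qquad
D_t''=\nabla^{0,1}+t\theta .
\]
The K\"ahler identities for harmonic bundles \cite[\S2]{Si} are local, and
they give $\Delta_{D_t}=2\Delta_{D_t''}$.

Let $U_t$ multiply forms of type $(p,q)$ by $t^p$. It is unitary, and
$U_tD_1''U_t^{-1}=D_t''$. By Lemma~\ref{l:hodge}, it maps $\Hh^1(D_1)$
isomorphically onto $\Hh^1(D_t)$. Theorem~\ref{t:hodge} now shows that
$H^1(M,D_t)\neq0$ for every $t$. The forms $t\theta+\overline{t\theta}$
have distinct cohomology classes, so the connections $D_t$ have distinct
monodromies.
\end{proof}

The remaining step is algebraic, and is the same as in the compact case;
compare \cite{AN,Ar}.

\begin{proof}[Proof of Theorem~\ref{t:main}(3)]
By a theorem of Malcev \cite{Se}, a virtually polycyclic group has a
subgroup of finite index whose commutator subgroup is nilpotent. Passing
to a finite covering, we may assume that $N=[\pi,\pi]$ is nilpotent. It is
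finitely generated. Let $N=N_1\supset N_2\supset\cdots$ be its lower
central series. Put $A=\pi/N$ and $Q=(N_1/N_2)\otimes\C$.

For a nontrivial character $\varrho$, all the groups $H^i(A,\C_\varrho)$
vanish. The inflation--restriction sequence therefore gives
\[
H^1(\pi,\C_\varrho)\cong\Hom_A(Q,\C_\varrho).
\]
This is nonzero exactly when $\varrho$ is one of the finitely many weights
of $A$ on $Q$. By Lemma~\ref{l:jump}, all these weights are unitary. Since
$A$ acts on $Q$ by integer matrices, Kronecker's theorem shows that the
eigenvalues are roots of unity.

Hence a subgroup $A'\subset A$ of finite index acts unipotently on $Q$. It
also acts unipotently on $(N_i/N_{i+1})\otimes\C$, which is a quotient of
$Q^{\otimes i}$. After shrinking $A'$, we may assume that it acts
trivially on the finite torsion subgroup of each $N_i/N_{i+1}$. The
preimage of $A'$ in $\pi$ then has a finite central series, so it is
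nilpotent.
\end{proof}

\section{Punctured solvmanifolds}\label{s:solv}

A solvmanifold is a quotient $\Gamma\backslash G$ of a simply connected
solvable Lie group by a lattice, and it is a nilmanifold if $G$ is
nilpotent. It is closed and aspherical, with polycyclic fundamental group.

The following lemma is due to Benson and Gordon \cite{BG} for symplectic
classes. We include the proof because Corollary~\ref{c:lef} does not
guarantee that $w^n\neq0$.

\begin{lemma}\label{l:nil}
Let $X$ be a nilmanifold of dimension $2n$ which is not a torus. For every
$w\in H^2(X)$, the pairing $(x,y)\mapsto\int_Xxyw^{n-1}$ on $H^1(X)$ is
degenerate.
\end{lemma}

\begin{proof}
By Nomizu's theorem \cite{No}, the complex $\wedge^\bullet\g^*$ of
invariant forms computes $H^\bullet(X)$. Represent $w$ by a closed form
$\sigma\in\wedge^2\g^*$. Choose $z\neq0$ in the last nonzero term of the
lower central series of $\g$. As $z$ is central, $\alpha=i_z\sigma$ is
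closed. As $z\in[\g,\g]$, every closed invariant 1-form $\beta$ vanishes
on $z$. The form $\beta\wedge\sigma^n$ is zero by degree, so
\[
0=i_z(\beta\wedge\sigma^n)=-n\,\beta\wedge\alpha\wedge\sigma^{n-1}.
\]
If $\alpha\neq0$, it is a nonzero element of the radical of the pairing.
If $\alpha=0$, then $i_z$ annihilates the top-degree form
$\beta\wedge\beta'\wedge\sigma^{n-1}$ for all closed $\beta,\beta'$. The
pairing then vanishes identically on $H^1(X)\neq0$.
\end{proof}

\begin{theorem}\label{t:solv}
Let $X$ be a closed aspherical $2n$-manifold with virtually polycyclic
fundamental group. If $X\setminus\{p\}$ admits a complete K\"ahler metric,
then $X$ is homotopy equivalent to a compact flat K\"ahler manifold.

If $X$ is a solvmanifold, then $X\setminus\{p\}$ admits a complete
K\"ahler metric if and only if $X$ is diffeomorphic to a flat K\"ahler
manifold. If $X$ is a nilmanifold, this happens if and only if $X$ is a
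torus.
\end{theorem}

\begin{proof}
The manifold $M=X\setminus\{p\}$ has a simply connected end, and
$\pi=\pi_1(M)=\pi_1(X)$ is torsion-free. By Theorem~\ref{t:main}, some
finite covering $X'$ of $X$ has nilpotent fundamental group. By Malcev's
embedding theorem, $X'$ is homotopy equivalent to a nilmanifold. The
corresponding covering of $M$ is $X'$ with finitely many points removed.
Corollary~\ref{c:lef} and Lemma~\ref{l:nil} show that this nilmanifold is
a torus.

Thus $\pi$ is torsion-free and virtually $\Z^{2n}$. It is therefore the
fundamental group of a compact flat manifold $X_0$, which is homotopy
equivalent to $X$. Let $\Lambda\subset\pi$ be the subgroup of
translations. The finite group $\pi/\Lambda$ acts by holomorphic
isometries on the covering of $M$ defined by $\Lambda$. By
Corollary~\ref{c:hodge}, it preserves a complex structure on
$\Hom(\Lambda,\R)$. So the holonomy representation $\Lambda\otimes\R$ of
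$X_0$ has an invariant complex structure. An invariant Hermitian inner
product, obtained by averaging, makes $X_0$ a flat K\"ahler manifold.

Solvmanifolds and compact flat manifolds are infra-solvmanifolds, and two
compact infra-solvmanifolds with isomorphic fundamental groups are
diffeomorphic \cite{Ba}. Hence $X$ is diffeomorphic to $X_0$ if it is a
solvmanifold. If it is a nilmanifold, we may take $X'=X$ above. The
converse statements follow from Example~\ref{e:punct}.
\end{proof}

Our last example shows that Theorem~\ref{t:main} excludes manifolds which
pass the test of Corollary~\ref{c:lef} on every finite covering.

\begin{example}
Let $Y$ be the mapping torus of the automorphism
$\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ of $T^2$, and
let $X=Y\times S^1$. Solvmanifolds of this kind were studied by
Fern\'andez and Gray \cite{FG}. Every finite covering of $X$ has the real
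cohomology ring of $T^2\times S^2$, and so has the hard Lefschetz
property. However, $\pi_1(X)$ is polycyclic and not virtually nilpotent.
Hence $X\setminus\{p\}$, although parallelizable, has no complete K\"ahler
metric.
\end{example}

\end{document}
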